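# On the exceptional frequencies in the Ten Martini Problem for analytic potentials

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the quasi-periodic Schrödinger operators generated by a fixed non-constant real analytic function on the circle. We prove that there are at most countably many irrational frequencies for which the Lyapunov exponent vanishes on an interval of energies. Together with a recent theorem of Ge, Jitomirskaya and You on positive exponents, this gives Cantor spectrum for all but countably many frequencies. The proof rests on quasi-analytic continuation in the frequency.

## 1. Introduction

This note concerns the spectrum $\Sigma_\alpha$ of the operators
$$(H_{\alpha,x}u)_n=u_{n+1}+u_{n-1}+v(x+n\alpha)u_n,\qquad u\in\ell^2(\mathbb Z),$$
where $v$ is a non-constant real analytic function on $\mathbb T=\mathbb R/\mathbb Z$ and the frequency $\alpha$ is irrational. When $v$ is a cosine, $\Sigma_\alpha$ is a Cantor set for every irrational $\alpha$. This is the Ten Martini Problem, solved by Avila and Jitomirskaya [AJ].

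Ge, Jitomirskaya and You [GJY1] raised the conjecture that the same holds for every analytic potential, along with weaker generic versions. As reported in [GJY3], Argentieri and Avila have since announced small analytic potentials whose spectrum contains an interval. For a potential given in advance, this leaves two questions:

a) *For how many frequencies can the spectrum contain an interval?*

b) *Can such an interval persist when the frequency is moved?*

Where the Lyapunov exponent is positive, the answer is known. Goldstein and Schlag [GS] excluded intervals for almost every frequency, and Ge, Jitomirskaya and You [GJY3] have now done so for every irrational frequency; see also [HSY]. Where the exponent vanishes, the results in the literature restrict the potential. They cover, for instance, generic small potentials [E, P] and the open class of Type I operators [GJY2]. The examples of Argentieri and Avila belong to this second regime.

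We treat the regime of zero exponent with no assumption on the potential and no arithmetic assumption on the frequency. We show that the exceptional frequencies form a countable set; see Theorem 2 and Corollary 3.

The main idea comes from the work of Carminati, Marmi, Sauzin and Sorrentino [CMSS] on Mather's $\beta$-function, which builds on [CMS, MS]. They extend a function of the frequency to a complex domain that touches the real axis away from the rationals and reaches $i\infty$. Quasi-analyticity then shows that a real set of positive measure determines the function. We apply this scheme to the squared length of a spectral gap. An uncountable set may have measure zero and consist of Liouville numbers, so we need a uniqueness argument that works at a single, arbitrary irrational point.

Section 2 recalls the spectral theory we use, and Section 3 states the results. Section 4 contains the tools, and Section 5 proves the main theorem. A semiclassical estimate is deferred to Appendix A.

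## 2. A synopsis of the spectral theory of one-frequency operators

We fix $v$ and write $\|v\|=\max_{\mathbb T}|v|$ and $\mathbb H=\{\operatorname{Im}z>0\}$. The letters $c,C$ denote positive constants. For the background recalled here, see [DF].

For irrational $\alpha$, the set $\Sigma_\alpha$ is compact, independent of $x$, and has no isolated points. It is therefore a Cantor set if and only if it contains no interval. The integrated density of states $N_\alpha$ is continuous, and $dN_\alpha$ is a probability measure with support $\Sigma_\alpha$. The Lyapunov exponent is given by the Thouless formula
$$L_\alpha(E)=\int\log|E-\tau|\,dN_\alpha(\tau).$$
It is non-negative, positive off $\Sigma_\alpha$, and continuous in $E$ [BJ].

For real $\alpha,x$ and $E\in\mathbb H$, the *Weyl functions* are
$$g^\pm(E,x;\alpha)=\cfrac{1}{E-v(x\pm\alpha)-\cfrac{1}{E-v(x\pm2\alpha)-\cdots}}\ .\tag{2.1}$$
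They have negative imaginary part and satisfy the Riccati equations
$$g^\pm(x\mp\alpha)\,\big(E-v(x)-g^\pm(x)\big)=1.\tag{2.2}$$
Put $\phi^\pm=\log g^\pm$, with $-\pi<\operatorname{Im}\phi^\pm<0$. For irrational $\alpha$,
$$\int_{\mathbb T}\phi^\pm(E,x;\alpha)\,dx=-\int\log(E-\tau)\,dN_\alpha(\tau).\tag{2.3}$$
For $\operatorname{Im}E<0$ we *define*
$$\phi^\pm(E,x;\alpha)=-\overline{\phi^\mp(\bar E,x\pm\alpha;\alpha)}.\tag{2.4}$$
Given an open interval $I$, set $\Omega_I=(\mathbb C\setminus\mathbb R)\cup I$.

**Theorem (Kotani [Ko], Simon [Si]).** *If $\alpha$ is irrational and $L_\alpha=0$ on $I$, then $\phi^\pm(\cdot,\cdot\,;\alpha)$ extend to continuous functions on $\Omega_I\times\mathbb T$, holomorphic in $E$.*

This is usually stated for almost every $x$. The form above follows by Montel's theorem, since $\operatorname{Im}\phi^\pm$ is bounded and $\phi^\pm$ is continuous in $x$ for non-real $E$. The use of this extension to exclude intervals goes back to [AJ].

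The next result is needed only for Corollary 3.

**Theorem (Ge, Jitomirskaya, You [GJY3]).** *For every non-constant real analytic $v$ and every irrational $\alpha$, the set $\{E\in\Sigma_\alpha:L_\alpha(E)>0\}$ contains no interval.*

We also record the standard properties of the quasi-momentum.

**Lemma 1.** *Let $\alpha$ be irrational and let $L_\alpha=0$ on $I$. Then $\theta(E)=\frac1{\pi i}\int_{\mathbb T}\phi^\pm(E,x;\alpha)\,dx$ is injective on $\Omega_I$ and maps $I$ onto an open interval $J\subset(-1,0)$. Its image contains the strip $\{\operatorname{Re}\theta\in J\}$. Moreover, $\operatorname{Re}\theta\in(-1,0)$ on $\mathbb H$, and $e^{-\pi i\theta(E)}=E+O(1)$ as $E\to\infty$ in $\mathbb H$.*

*Proof.* On $\mathbb H$ we have $\theta=\frac i\pi\int\log(E-\tau)\,dN_\alpha$. This gives the last two assertions. It also shows that $\operatorname{Im}\theta=L_\alpha/\pi>0$, and that $\operatorname{Re}\theta$ extends continuously to $\mathbb R$ with boundary values $N_\alpha-1$. Since $\operatorname{Re}\theta'>0$ on the convex set $\mathbb H$, the map $\theta$ is injective there.

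By (2.4), $\theta(\bar E)=\overline{\theta(E)}$. So $\theta$ is real on $I$, and $\theta'>0$ on $I$ because $\theta(\mathbb H)\subset\mathbb H$. Injectivity on $\Omega_I$ follows.

The set $\theta(\mathbb H)$ is open and meets the half-strip $S=\{\operatorname{Re}\theta\in J,\ \operatorname{Im}\theta>0\}$. Suppose that $E_n\in\mathbb H$ and $\theta(E_n)\to\theta_*\in S$. Then $(E_n)$ is bounded. A real limit point $E$ would satisfy $N_\alpha(E)-1\in J$, hence $E\in I$, and $\theta_*$ would be real. Thus $\theta(\mathbb H)\cap S$ is also closed in $S$, and so equals $S$. We conclude by reflection. ∎

## 3. Statement of the main result

For a non-empty open interval $I$, let
$$Z_I=\{\alpha\in\mathbb R\setminus\mathbb Q:\ L_\alpha(E)=0\text{ for all }E\in I\}.$$

**Theorem 2.** *Let $v$ be real analytic and non-constant. Then:*

(i) *the non-isolated points of the sets $Z_I$, taken over all $I$, span a finite-dimensional vector space over $\mathbb Q$;*

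(ii) *there are at most countably many irrational $\alpha$ for which $L_\alpha$ vanishes on an interval.*

Part (ii) follows from part (i). Indeed, it suffices to consider intervals with rational endpoints, and each $Z_I$ has at most countably many isolated points.

**Corollary 3.** *For every non-constant real analytic $v$, the spectrum $\Sigma_\alpha$ is a Cantor set for all but countably many $\alpha$.*

*Proof.* Let $\alpha$ be irrational and suppose that $\Sigma_\alpha$ contains an open interval $I$. If $L_\alpha$ were positive at a point of $I$, it would be positive on a subinterval, contrary to [GJY3]. Hence $\alpha\in Z_I$, and Theorem 2 applies. ∎

**Remark.** If $v$ is small enough on a fixed complex strip, then $L_\alpha=0$ on $\Sigma_\alpha$ for every irrational $\alpha$, by the quantization of acceleration [A]. For such potentials Corollary 3 does not rely on [GJY3].

**Remark.** The examples announced by Argentieri and Avila show that the exceptional set cannot be omitted. If $\alpha$ is exceptional for $v$, then every $(\alpha+j)/m$, $j\in\mathbb Z$, is exceptional for $v(m\,\cdot)$. So the number of exceptional frequencies in $(0,1)$ has no bound independent of the potential. We do not know whether it can be infinite.

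## 4. Intermediate results

### 4.1. Gaps at complex frequency

For $\alpha\in\mathbb H$ and $t=\operatorname{Im}\alpha$, consider on $L^2(\mathbb R/2\mathbb Z)$ the operator
$$(T_\alpha\psi)(x)=\psi(x+\alpha)+\psi(x-\alpha)+v(x)\psi(x).$$
Its domain consists of the functions holomorphic in $|\operatorname{Im}x|<t$ with $L^2$ boundary values. For real $\alpha$, the same eigenvalue equation describes Bloch waves at gap edges. For complex $\alpha$, difference equations of this kind correspond to bundles on elliptic curves [EF], although we shall not use that language.

Write $T_\alpha=D_\alpha+v$, where $D_\alpha e^{\pi inx}=d_ne^{\pi inx}$ and $d_n=2\cos\pi n\alpha$. The operator $D_\alpha$ is normal, and its resolvent is compact and holomorphic in $\alpha$. The spectrum of $T_\alpha$ therefore consists of eigenvalues of finite multiplicity, lying in the closed discs $B_n$ of centre $d_n$ and radius $\|v\|$, $n\ge0$.

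If a Jordan curve avoids the spectrum, then for nearby $\alpha$ the number of eigenvalues inside it is constant, and their symmetric functions are holomorphic [Ka, Ch. VII]. Eigenvalues are always counted with algebraic multiplicity.

For $k\ge1$, $n\ge0$ and $n\ne k$,
$$|d_k-d_n|=4\Big|\sin\tfrac{\pi(k+n)\alpha}2\,\sin\tfrac{\pi(k-n)\alpha}2\Big|\ \ge\ 4\sinh\tfrac{\pi kt}2\,\sinh\tfrac{\pi t}2 .$$
Hence there are numbers $t_k\to0$ such that $B_k$ is disjoint from the other discs when $t>t_k$. Deforming $v$ to $0$, we see that $B_k$ then contains exactly two eigenvalues $E_k',E_k''$. The function
$$\Gamma_k(\alpha)=(E_k'-E_k'')^2$$
is holomorphic on $\{\operatorname{Im}\alpha>t_k\}$.

**Definition.** The label $k\ge1$ is *collapsed* if $\Gamma_k\equiv0$.

This property depends on $v$ alone. The next proposition, proved in Appendix A, is the only step in the proof of Theorem 2 that uses the fact that $v$ is non-constant.

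**Proposition 4.** *There is an integer $M$ such that, for every sufficiently large $k$, at least one of the labels $k+1,\dots,k+M$ is not collapsed.*

### 4.2. A uniqueness property at one point

Let $a\in\mathbb R$, and write $\epsilon=\alpha-a$. Let $\mu$ be a positive, compactly supported measure on $\mathbb R$ of total mass $\frac12$, with $\mu(\{a\})=0$. Define
$$\Psi(\alpha)=\frac1{a-\alpha}-\int\frac{d\mu(\tau)}{\tau-\alpha},\qquad G_R=\{\alpha\in\mathbb H:\operatorname{Im}\Psi(\alpha)>R\}.$$
We shall take $\mu$ to be carried by the rationals. Then $G_R$ avoids the resonances, as does the complex frequency domain of [CMSS].

**Lemma 5.** *Let $R\ge1$.*

(i) *$G_R$ is connected and contains $a+it$ for $0<t<\frac1{2R}$. On $G_R$ we have $|\epsilon|<1/R$ and $\operatorname{Im}\alpha>|\epsilon|^2$.*

(ii) *$\int|\alpha-\tau|^{-1}d\mu(\tau)=o(1/|\epsilon|)$ as $\alpha\to a$ in $G_R$.*

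(iii) *If $f$ is holomorphic on $G_R$ and $|f(\alpha)|\le Ce^{-c/|\epsilon|}$, then $f\equiv0$.*

*Proof.* We have
$$\operatorname{Im}\Psi(\alpha)=\frac{\operatorname{Im}\alpha}{|\epsilon|^2}\Big(1-\int\frac{|\epsilon|^2}{|\alpha-\tau|^2}\,d\mu(\tau)\Big).$$
This gives (i), apart from connectedness. It also shows that the last integral is less than $1$ on $G_R$. By the Cauchy–Schwarz inequality, for every Borel set $Y$,
$$|\epsilon|\int_Y\frac{d\mu(\tau)}{|\alpha-\tau|}\le\mu(Y)^{1/2}.$$
Taking for $Y$ a short interval around $a$ proves (ii). Taking $Y=\mathbb R$ gives $|\Psi(\alpha)|\le2/|\epsilon|$.

Next we show that every $z\in\mathbb H$ has exactly one preimage in $\mathbb H$ under $\Psi$. The argument is the one used for subordination functions in free probability [BB]. The variable $\zeta=1/(a-\alpha)$ ranges over $\mathbb H$, and $\Psi(\alpha)=z$ means that $\zeta$ is a fixed point of
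$$F(\zeta)=z+\int\frac{d\mu(\tau)}{\tau-\alpha}.$$
The map $F$ sends $\mathbb H$ into $\{\operatorname{Im}\zeta>\operatorname{Im}z\}$, so it has at most one fixed point. If it had none, Wolff's theorem would give a boundary point all of whose horodiscs are invariant. This point cannot be finite, because small horodiscs miss the range of $F$. It cannot be $\infty$, because $\operatorname{Im}F(iy)\le\operatorname{Im}z+y/2$.

Thus $\Psi$ maps $G_R$ conformally onto $\{\operatorname{Im}z>R\}$, and $G_R$ is connected. In (iii), $|f\circ\Psi^{-1}(z)|\le Ce^{-c|z|/2}$ on this half-plane. A bounded holomorphic function with this decay has a divergent logarithmic integral, so it vanishes identically. This is the classical argument behind Watson's uniqueness theorem. ∎

### 4.3. Derivatives with respect to the frequency

Let $\hat\phi^\pm_m(E;\alpha)$ be the Fourier coefficients of $\phi^\pm$ in $x$, and put $\eta=\min\{1,|\operatorname{Im}E|\}$.

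**Lemma 6.** *For non-real $E$, the functions $\phi^\pm$ are smooth in $(x,\alpha)\in\mathbb T\times\mathbb R$. For $j\ge0$ and $m\in\mathbb Z$ with $(j,m)\ne(0,0)$,*
$$|\partial_\alpha^j\hat\phi^\pm_m(E;\alpha)|\le j!^2\,(C/\eta)^{3j+4}\,e^{-c\eta|m|},$$
*where $c$ and $C$ depend only on $v$.*

*Proof.* Let $E\in\mathbb H$. Put $\xi_n=E-v(x\pm n\alpha)$ and $M_n(g)=1/(\xi_n-g)$. The logarithms of the convergents of (2.1) are $\phi^{[N]}=\log M_1\circ\dots\circ M_N(0)$. On the complex domain
$$|\operatorname{Im}x|\le c\eta,\qquad|\operatorname{Im}\alpha|\le c\eta/(N+2),\tag{4.1}$$
we have $\operatorname{Im}\xi_n\ge\eta/2$ for $n\le N+1$, provided $c$ is small.

Each such $M_n$ maps the closed lower half-plane into $\{\operatorname{Im}g<0,\ |g|\le2/\eta\}$. On this set it contracts the metric $|dg|/|\operatorname{Im}g|$ by the factor $(1+\eta^2/4)^{-1}$. The image under $M_N$ of the segment $[0,M_{N+1}(0)]$ has length at most $4/\eta^2$ in this metric. Since $|d\log g|\le|dg|/|\operatorname{Im}g|$, on (4.1) we get
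$$|\phi^{[N+1]}-\phi^{[N]}|\le4\eta^{-2}(1+\eta^2/4)^{1-N}.$$
Moreover, $\phi^{[1]}$ differs by at most $C/\eta$ from a function of $E$ alone.

Apply Cauchy's estimates on (4.1) to each difference, and sum over $N$ using
$$\sum_N(N+2)^je^{-c\eta^2N}\le j!\,(C/\eta^2)^{j+1}.$$
This proves the lemma for $E\in\mathbb H$. For $\operatorname{Im}E<0$ the same argument applies to (2.4), since the extra shift by $\pm\alpha$ only changes the sampling points by one step. ∎

For a single frequency in $Z_I$, the derivatives in $\alpha$ need not cross the real axis. They do so at an accumulation point.

**Lemma 7.** *Let $a$ be a non-isolated point of $Z_I$, and put $\phi_j^\pm=\frac1{j!}\partial_\alpha^j\phi^\pm|_{\alpha=a}$. The Fourier coefficients $\hat\phi^\pm_{j,m}(E)$ of $\phi^\pm_j$ extend holomorphically to $\Omega_I$. If $X$ is the union of $\{\operatorname{Im}E\ge1\}$ and a compact subset of $\Omega_I$, there are $C,h>0$ such that*
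$$|\hat\phi^\pm_{j,m}(E)|\le C^{j+1}j!\,e^{-4\pi h|m|}\qquad\big(E\in X,\ (j,m)\ne(0,0)\big).\tag{4.2}$$

*Proof.* Suppose that $f$ is holomorphic on $\Omega_I$ and that $|f|\le A\eta^{-p}e^{-b\eta}$ off the real axis, with $p,b\ge0$. Then on any compact set $X_0\subset\Omega_I$,
$$|f|\le A\,C^p\,e^{-b/C},\qquad C=C(X_0).\tag{4.3}$$
To see this, bound $\log|f(E)|$ by its mean over a circle centred at $E$, of a small radius depending only on $X_0$. On these circles the mean of $\log(1/\eta)$ is bounded above, and the mean of $\eta$ is bounded below by a positive constant.

Fix $m$ and the sign, and argue by induction on $j$. The case $j=0$ is Kotani's theorem. For $j\ge1$, take $a+\epsilon_\nu\in Z_I$ with $0\ne\epsilon_\nu\to0$, and set
$$f_\nu=\epsilon_\nu^{-j}\Big(\hat\phi_m(\cdot\,;a+\epsilon_\nu)-\sum_{i<j}\hat\phi_{i,m}\,\epsilon_\nu^i\Big).$$
These functions are holomorphic on $\Omega_I$, by Kotani's theorem and the inductive hypothesis. Off the real axis, Taylor's formula and Lemma 6 show that they converge to $\hat\phi_{j,m}$ and are bounded by $j!\,(C/\eta)^{3j+4}e^{-c\eta|m|}$. By (4.3) they are locally uniformly bounded on $\Omega_I$, so Vitali's theorem gives the extension. Finally, (4.2) follows from Lemma 6 and (4.3). ∎

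## 5. Proof of Theorem 2

Fix a non-isolated point $a$ of some $Z_I$. Let $\theta$ and $J$ be given by Lemma 1 at the frequency $a$, and let $\mathcal E$ be the inverse of $\theta$. Choose a non-degenerate compact interval $J_1\subset J$ and put
$$\Pi=\{\theta\in\mathbb C:\operatorname{Re}\theta\in J_1,\ \operatorname{Im}\theta\ge-1\}.$$
On $\Pi$ we have $\mathcal E(\theta)=e^{-\pi i\theta}+O(1)$. Since $J_1\subset(-1,0)$, the set $\mathcal E(\Pi)$ is contained in a set $X$ as in Lemma 7. We fix the corresponding $h$.

Throughout this section $E=\mathcal E(\theta)$ with $\theta\in\Pi$, and $\alpha=a+\epsilon$. All constants are uniform in $\theta$. Note that $|e^{-\pi i\theta}|$ is comparable to $1+|E|$.

**Lemma 8.** *For small complex $\epsilon\ne0$ there are functions $\tilde\phi^\pm(E,x)$, holomorphic in $E$ and in $|\operatorname{Im}x|\le h$ and continuous in $\epsilon$, with the following properties. We write $\tilde g^\pm=\exp\tilde\phi^\pm$.*

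(i) *The $m$-th Fourier coefficient of $\tilde\phi^\pm-\phi_0^\pm$ is at most $C|\epsilon|e^{-4\pi h|m|}$ in modulus. The functions $\tilde\phi^+$ and $\tilde\phi^-$ have the same mean $\pi i\,\Theta_\alpha(\theta)$, and $|\Theta_\alpha(\theta)-\theta|\le C_0|\epsilon|$ for some $C_0\ge1$.*

(ii) *For real $x$, the residuals*
$$r^\pm(x)=\tilde g^\pm(x\mp\alpha)\big(E-v(x)-\tilde g^\pm(x)\big)-1$$
*satisfy $|r^\pm|\le Ce^{-c_0/|\epsilon|}$ for some $c_0>0$.*

(iii) *For real $x$, the function $W=E-v-\tilde g^+-\tilde g^-$ satisfies $|W|\ge c(1+|E|)$.*

*Proof.* We truncate the Taylor series near its least term. For real $s\ge1$ and $n=\lfloor s\rfloor$, put
$$P^\pm_s(z)=\sum_{j<n}\phi^\pm_jz^j+(s-n)\phi^\pm_nz^n.$$
Let $|z|\le1/(C_1s)$ with $C_1$ large. By (4.2) and $j!\le j\,n^{j-1}$, the Fourier coefficients of $P_s^\pm(z)-\phi^\pm_0$ are bounded by $C|z|e^{-4\pi h|m|}$. In particular, $|\exp P^\pm_s(z)|\le C/(1+|E|)$ for $|\operatorname{Im}x|\le h$.

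Form the residual in (ii) with $\exp P_s^\pm(z)$ in place of $\tilde g^\pm$ and $a+z$ in place of $\alpha$. It is holomorphic in $z$ and bounded uniformly in $s$ on the disc $|z|\le1/(C_1s)$. It vanishes to order $n$ at $z=0$. Indeed, this follows from (2.2) when $E\in\mathbb H$, and by analytic continuation for the remaining $E$. By the Schwarz lemma, the residual is at most $C(C_1s|z|)^n$.

Now take $s=1/(2C_1|\epsilon|)$ and $\tilde\phi^\pm=P_s^\pm(\epsilon)$. This gives (ii) and the estimates in (i). The two means agree because $\hat\phi^+_{j,0}=\hat\phi^-_{j,0}$, by (2.3) and the density of the irrationals.

For (iii), let $W_0=E-v-e^{\phi_0^+}-e^{\phi_0^-}$. Then $\operatorname{Im}W_0>0$ for $E\in\mathbb H$. By (2.2) and (2.4), $W_0(\bar E)=-\overline{W_0(E)}$, so the same holds in the lower half-plane. It holds on $I$ by the minimum principle. Since $W_0=E+O(1)$ on $\mathcal E(\Pi)$, compactness gives $|W_0|\ge c(1+|E|)$. Finally, $W-W_0=O(|\epsilon|)$. ∎

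We now apply Lemma 5 with the measure
$$\mu=\kappa_0\sum_{m\ge1}\ \sum_{p\in\mathbb Z:\ |p/m-a|\le1}e^{-2\pi hm}\,\delta_{p/m},$$
where $\kappa_0$ makes the total mass equal to $\frac12$. Since $a$ is irrational, $\mu(\{a\})=0$. Let $\Lambda_\alpha=\mathbb Z\alpha+2\mathbb Z$.

**Lemma 9.** *There are $c_1>0$ and $R_0\ge1$ with the following property. If $\alpha\in G_{R_0}$, $\theta\in\Pi$, and $\mathcal E(\theta)$ is an eigenvalue of $T_\alpha$, then*
$$\operatorname{dist}\big(\Theta_\alpha(\theta),\Lambda_\alpha\big)\le\delta(\alpha):=e^{-c_1/|\epsilon|}.$$

*Proof.* Write $\Theta=\Theta_\alpha(\theta)$ and $\Delta=\min\{1,\operatorname{dist}(\Theta,\Lambda_\alpha)\}$. We may assume that $\Delta>0$. We shall use the elementary bound
$$|e^{\pi iz}-1|\ge c\min\{1,\operatorname{dist}(z,2\mathbb Z)\},\qquad z\in\mathbb C.\tag{5.1}$$

Solve by Fourier series the equations
$$\tilde\phi^\pm(x)=\pi i\Theta+\chi^\pm(x)-\chi^\pm(x\pm\alpha),$$
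with $\chi^\pm$ of zero mean. By (4.2), Lemma 8(i), (5.1) and Lemma 5(ii),
$$K:=\max_\pm\sup_{|\operatorname{Im}x|\le h}|\chi^\pm|\le C\sum_{m\ge1}\frac{e^{-2\pi hm}}{\min\{1,\operatorname{dist}(m\alpha,\mathbb Z)\}}\le C+C\int\frac{d\mu(\tau)}{|\alpha-\tau|}=o(1/|\epsilon|).$$

Let $\psi\ne0$ satisfy $T_\alpha\psi=E\psi$, and put
$$y^\pm(x)=\psi(x\pm\alpha)-\tilde g^\pm(x)\psi(x).$$
The eigenvalue equation gives, almost everywhere on the real line,
$$y^++y^-=W\psi,\qquad y^\pm(x\mp\alpha)-\tilde g^\pm(x\mp\alpha)\,y^\pm(x)=-r^\pm(x)\psi(x).$$
In terms of $u^\pm=e^{-\chi^\pm}y^\pm$, the second identity reads
$$u^\pm(x\mp\alpha)-e^{\pi i\Theta}u^\pm(x)=-e^{-\chi^\pm(x\mp\alpha)}r^\pm(x)\psi(x).$$
The function $u^\pm$ is $2$-periodic and holomorphic between the lines $\mathbb R$ and $\mathbb R\mp\alpha$, with $L^2$ boundary values. So the left side multiplies its $n$-th Fourier coefficient by $e^{\mp\pi in\alpha}-e^{\pi i\Theta}$. By (5.1), this multiplier has modulus at least $c\,|e^{\pi i\Theta}|\,\Delta$.

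Using Lemma 8, we obtain
$$c(1+|E|)\|\psi\|_2\le\|y^+\|_2+\|y^-\|_2\le C(1+|E|)\,\Delta^{-1}e^{2K}e^{-c_0/|\epsilon|}\,\|\psi\|_2 .$$
Since $K=o(1/|\epsilon|)$, the lemma holds with $c_1=c_0/2$ and $R_0$ large. ∎

**Proposition 10.** *There is a non-empty open interval $J_a$ such that every sufficiently large $k$ with $ka\in J_a+2\mathbb Z$ is collapsed.*

*Proof.* Let $J_a$ be the open middle fifth of $J_1$, and let $\rho$ be its length. Increase $R_0$ so that, on $G_{R_0}$,
$$4\delta(\alpha)<|\epsilon|^2,\qquad C_0|\epsilon|<\rho/10.$$
By Lemma 5(i), distinct points of $\Lambda_\alpha$ are then more than $4\delta(\alpha)$ apart.

Since $a$ is irrational, the length of the shortest non-zero vector of $\Lambda_{a+it}$, divided by $t$, tends to infinity as $t\to0$. We can therefore fix $\alpha_*=a+it_*$, with $0<t_*<1/(2R_0)$, such that distinct points of $\Lambda_{\alpha_*}$ are more than $4C_0t_*$ apart.

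Let $k$ be large, with $ka+2l\in J_a$ for some $l\in\mathbb Z$. Put
$$\theta_k(\alpha)=k\alpha+2l\in\Lambda_\alpha,\qquad U=\{\alpha\in G_{R_0}:k|\operatorname{Re}\epsilon|<\rho\}.$$

*Step 1: an isolated group of eigenvalues.* For $\alpha\in U$, the disc of centre $\theta_k(\alpha)$ and radius $\rho$ lies in $\Pi$. On the concentric disc $V_\alpha$ of radius $\rho/2$, Cauchy's estimate gives $|\Theta_\alpha'-1|\le\frac15$. Hence $\Theta_\alpha$ is injective on $V_\alpha$, and its image contains the disc of radius $\rho/3$ about $\theta_k(\alpha)$. Therefore
$$\mathcal D(\alpha)=\mathcal E\big(\{\theta\in V_\alpha:|\Theta_\alpha(\theta)-\theta_k(\alpha)|<2\delta(\alpha)\}\big)$$
is a Jordan domain whose boundary moves continuously with $\alpha$. By Lemma 9, this boundary contains no eigenvalue of $T_\alpha$.

Let $U'$ be the component of $U$ containing the segment $(a,\alpha_*]$. The number of eigenvalues in $\mathcal D(\alpha)$ is constant on $U'$, and their symmetric functions are holomorphic there.

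*Step 2: identification at $\alpha_*$.* We claim that, for large $k$, the eigenvalues of $T_{\alpha_*}$ in $\mathcal D(\alpha_*)$ are exactly $E_k'$ and $E_k''$. In this step, $o(1)$ refers to $k\to\infty$.

Let $\mathcal E(\theta)\in\mathcal D(\alpha_*)$ be an eigenvalue. It lies in some disc $B_n$, so $e^{-\pi i\theta}=e^{-\pi in\alpha_*}+O(1)$. Since $\operatorname{Im}\theta\to\infty$ with $k$, we get $\theta=n\alpha_*+2l'+o(1)$ for some integer $l'$. On the other hand, $|\theta-\theta_k(\alpha_*)|\le2C_0t_*$. The separation of the lattice points forces $n=k$.

Conversely, let $E\in B_k$ be an eigenvalue. Then $E=e^{-\pi i\theta_k(\alpha_*)}+O(1)$, so $E\in\mathbb H$, and Lemma 1 gives $\theta(E)=\theta_k(\alpha_*)+o(1)$. The point $\Theta_{\alpha_*}(\theta(E))$ is thus within $2C_0t_*$ of $\theta_k(\alpha_*)$. By Lemma 9 it is also within $\delta(\alpha_*)$ of a lattice point, which can only be $\theta_k(\alpha_*)$. Hence $E\in\mathcal D(\alpha_*)$.

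*Step 3: unique continuation.* By the first two steps, $\mathcal D(\alpha)$ contains exactly two eigenvalues for every $\alpha\in U'$. Their squared difference $f(\alpha)$ is holomorphic on $U'$ and coincides with $\Gamma_k$ near $\alpha_*$.

For $R\ge\max\{R_0,k/\rho\}$, the set $G_R$ is connected, lies in $U$, and meets $(a,\alpha_*]$. So $G_R\subset U'$. On $G_R$ the point $\theta_k(\alpha)$ stays bounded, whence
$$|f(\alpha)|\le\big(\operatorname{diam}\mathcal D(\alpha)\big)^2\le C\,e^{-2c_1/|\epsilon|}.$$
By Lemma 5(iii), $f$ vanishes on $G_R$, and hence on $U'$. Therefore $\Gamma_k\equiv0$. ∎

We can now finish the proof of Theorem 2. Let $M$ be as in Proposition 4, and suppose that (i) fails. Then there are $a_1,\dots,a_M$, each a non-isolated point of some $Z_I$, such that $1,a_1,\dots,a_M$ are linearly independent over $\mathbb Q$. By Kronecker's theorem, there are arbitrarily large $k$ with
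$$(k+i)\,a_i\in J_{a_i}+2\mathbb Z\qquad(i=1,\dots,M).$$
By Proposition 10, the labels $k+1,\dots,k+M$ are then all collapsed. This contradicts Proposition 4. ∎

## Appendix A. Proof of Proposition 4

We restrict to $\alpha=it$ with $t>0$. Then $T=T_{it}=A+v$ is self-adjoint, where
$$A=2\cosh(tp)\ge2,\qquad p=-i\partial_x.$$
For $\sigma\in\{0,1\}$, it preserves the subspace $\mathcal H_\sigma=\{\psi:\psi(x+1)=(-1)^\sigma\psi(x)\}$. Let $\lambda^\sigma_0(t)\le\lambda^\sigma_1(t)\le\cdots$ be its eigenvalues there. They are continuous and non-decreasing in $t$.

For large $t$, comparison with $v=0$ shows that the pair $E_k',E_k''$ is $\lambda^\sigma_{k-1},\lambda^\sigma_k$, where $\sigma\equiv k\pmod2$.

For a $2$-periodic function $f$ holomorphic near the strip $|\operatorname{Im}x|\le t$,
$$[A,f]\psi=\sum_\pm\big(f(x\pm it)-f(x)\big)\psi(x\pm it),\qquad\|\psi(\cdot\pm it)\|_2\le\|A\psi\|_2.\tag{A.1}$$

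Since $v$ is non-constant, we can fix energies
$$\max\{\max v,\ 2+\min v\}<E_0<E_1<E_2<2+\max v$$
such that $E_0-2$ is a regular value of $v$.

**Lemma 11.** *Let $k$ be collapsed and $\sigma\equiv k\pmod 2$. If $\lambda^\sigma_{k-1}(t)>\max v-2$, then $\lambda^\sigma_{k-1}(t)=\lambda^\sigma_k(t)$.*

*Proof.* We first show that an eigenvalue $E>\max v-2$ has multiplicity at most two. The argument is the variation diminishing method of Pólya and Schoenberg.

For a non-zero real analytic function $f$ on $\mathbb R/2\mathbb Z$, let $S(f)$ be its number of sign changes and $Z(f)$ its number of distinct zeros. For $b>0$, Rolle's theorem applied to $e^{\pm x/b}f$ shows that $(1\pm b\partial_x)f$ changes sign strictly between consecutive zeros of $f$. Thus
$$S\big((1\pm b\partial_x)f\big)\ge Z(f)\ge S(f).\tag{A.2}$$

If the multiplicity were at least three, there would be a real eigenfunction $\psi\not\equiv0$ with $\psi(0)=\psi'(0)=0$. It satisfies $(A+2)\psi=(E+2-v)\psi$, where $E+2-v>0$. We also have the factorization
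$$A+2=4\prod_{j\ge0}(1-b_j\partial_x)^2(1+b_j\partial_x)^2,\qquad b_j=\frac t{(2j+1)\pi}.$$

The function $\psi_1=(1+b_0\partial_x)\psi$ vanishes at $0$ and also between consecutive zeros of $\psi$. So $Z(\psi_1)>Z(\psi)$, and $\psi_2=(1-b_0\partial_x)\psi_1$ satisfies $S(\psi_2)>S(\psi)$.

On the other hand, $\psi_2$ is the uniform limit of the functions obtained from $\frac14(E+2-v)\psi$ by inverting finitely many of the remaining factors. By (A.2), each of these functions has at most $S(\psi)$ sign changes. Hence $S(\psi_2)\le S(\psi)$, a contradiction.

Now $\lambda^\sigma_{k-1}=\lambda^\sigma_k$ for large values of the parameter, because $k$ is collapsed. Let $t'\ge t$ be the least number such that equality holds on $[t',\infty)$. By monotonicity, the common eigenvalue at $t'$ exceeds $\max v-2$, so it has multiplicity exactly two. The squared difference of the pair is therefore analytic near $t'$. It vanishes to the right of $t'$, hence also to the left. This forces $t'=t$. ∎

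The next lemma says that bands lying below the top of the potential barrier are narrow.

**Lemma 12.** *Let $\gamma>0$. For all small $t$ and all $j$, if $\lambda_j^\sigma\le E_1$ for some $\sigma$, then $|\lambda^0_j-\lambda^1_j|\le\gamma t$.*

*Proof.* We may assume that $\lambda^\sigma_j$ is the smaller of the two numbers. Let $V\subset\mathcal H_\sigma$ be spanned by the first $j+1$ eigenfunctions. On $V$ we have $\|A\psi\|_2\le C\|\psi\|_2$.

The function $w=\max\{E_2-2-v,0\}$ vanishes on an arc. So for any $\gamma'>0$ there is a real $1$-periodic trigonometric polynomial $f$ with mean $1$ and $\|wf\|_\infty\le\gamma'$.

Put $T'=T+w$, so that $T'\ge E_2$. By (A.1), the operator
$$Y=(T'f-fT)|_V=(wf+[A,f])|_V$$
has norm at most $\gamma'+C_ft$. Since $f|_V=\int_0^\infty e^{-sT'}\,Y\,e^{sT|_V}\,ds$, we obtain
$$\|f\psi\|_2\le\frac{\gamma'+C_ft}{E_2-E_1}\,\|\psi\|_2\qquad(\psi\in V).$$

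The entire function $u(x)=\exp\big(\pi i\int_0^xf\big)$ has modulus one on $\mathbb R$ and satisfies $u(x+1)=-u(x)$. Multiplication by $u$ maps $V$ isometrically into $\mathcal H_{1-\sigma}$. Using (A.1) and $u'=\pi ifu$, we get, for $\psi\in V$,
$$\langle Tu\psi,u\psi\rangle\le\lambda^\sigma_j\|\psi\|_2^2+2\pi t\,\|f\psi\|_2\|A\psi\|_2+C_ft^2\|\psi\|_2^2 .$$
Choose first $\gamma'$ and then $t$ small. The min–max principle gives $\lambda_j^{1-\sigma}\le\lambda_j^\sigma+\gamma t$. ∎

**Lemma 13.** *There is an integer $M\ge1$ such that, for all small $t$, at most $M$ of the eigenvalues $\lambda^0_j$ lie in $[E_0,E_0+t]$.*

*Proof.* We compare $T$ with a Hill operator. Let $F$ be the holomorphic function on $\mathbb C\setminus(-\infty,-2]$ defined by $F(2\cosh\xi)=\xi^2$ for $|\operatorname{Im}\xi|<\pi$. Cauchy's formula gives
$$F(z)-F(z')=\int_2^\infty2\operatorname{arccosh}(s/2)\Big(\frac1{s+z'}-\frac1{s+z}\Big)ds .$$
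Put $B=E_0-v>0$, $f_s=(s+B)^{-1}$ and $\kappa=F(B)$. Since $F(A)=t^2p^2$ and $A-B=T-E_0$,
$$(t^2p^2-\kappa)\psi=\int_2^\infty2\operatorname{arccosh}(s/2)\,(s+A)^{-1}\big(f_s(T-E_0)\psi+[A,f_s]\psi\big)\,ds .$$

We have $\|(s+A)^{-1}\|\le1/s$, and $|f_s|+|f_s'|\le C/s$ on a fixed strip. Let $V\subset\mathcal H_0$ be the spectral subspace of $T$ for $[E_0,E_0+t]$. By (A.1),
$$\|(t^2p^2-\kappa)\psi\|_2\le Ct\|\psi\|_2\qquad(\psi\in V).$$
Hence the operator $-t^2\partial_x^2-\kappa$ on $\mathbb T$ has at least $\dim V$ eigenvalues in $[-Ct,Ct]$.

The zeros of $\kappa$ are the points where $v=E_0-2$, and they are simple. We can therefore use the classical Bohr–Sommerfeld count. Uniformly for $\nu$ near $0$, the number of eigenvalues below $\nu$ is
$$\frac1{\pi t}\int_{\mathbb T}\sqrt{\max\{Q,0\}}\,dx+O(1),\qquad Q=\kappa+\nu.\tag{A.3}$$

We recall why. By Sturm theory, this number is, up to $O(1)$, the number of zeros in $[0,1]$ of a real solution of $t^2y''+Qy=0$. The region $Q\le t^{2/3}$ contains $O(1)$ zeros, by Sturm comparison, and contributes $O(1)$ to (A.3). On the region $Q>t^{2/3}$, the Liouville transformation gives (A.3) with an error controlled by $1+t\int Q^{-1/4}|(Q^{-1/4})''|\,dx=O(1)$.

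The integral in (A.3) is a Lipschitz function of $\nu$. Thus $\dim V=O(1)$. ∎

*Proof of Proposition 4.* Let $M$ be as in Lemma 13, and put $\gamma=1/(M+1)$.

Fix $k\ge1$. Then $\lambda^0_k(t)\to\infty$ as $t\to\infty$. For small $t$ we have $\lambda^0_k(t)<E_0$, by the min–max principle applied to trigonometric polynomials concentrated where $v<E_0-2$. So there is $t=t(k)$ with $\lambda^0_k(t)=E_0$. Moreover $t(k)\to0$ as $k\to\infty$, because the eigenvalues are monotone in $t$ and tend to infinity with $k$.

Suppose that $k$ is large and that $k+1,\dots,k+M$ are all collapsed. By Lemma 12, $|\lambda^1_k-E_0|\le\gamma t$. In particular, $\lambda_j^\sigma>\max v-2$ for all $j\ge k$ and both $\sigma$. We claim that
$$\max\{\lambda^0_{k+i},\lambda^1_{k+i}\}\le E_0+(i+1)\gamma t\qquad(0\le i\le M).$$
This holds for $i=0$. Assume it for $i-1$. Lemma 11 gives $\lambda^\sigma_{k+i}=\lambda^\sigma_{k+i-1}$ for one value of $\sigma$. This number is at most $E_0+t\le E_1$, so Lemma 12 bounds $\lambda^{1-\sigma}_{k+i}$ and proves the claim for $i$.

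The $M+1$ eigenvalues $\lambda^0_k,\dots,\lambda^0_{k+M}$ therefore lie in $[E_0,E_0+t]$. This contradicts Lemma 13. ∎

## References

[A] A. Avila, *Global theory of one-frequency Schrödinger operators*, Acta Math. 215 (2015).

[AJ] A. Avila, S. Jitomirskaya, *The Ten Martini Problem*, Ann. of Math. 170 (2009).

[BB] S. T. Belinschi, H. Bercovici, *A new approach to subordination results in free probability*, J. Anal. Math. 101 (2007).

[BJ] J. Bourgain, S. Jitomirskaya, *Continuity of the Lyapunov exponent for quasiperiodic operators with analytic potential*, J. Stat. Phys. 108 (2002).

[CMS] C. Carminati, S. Marmi, D. Sauzin, *There is only one KAM curve*, Nonlinearity 27 (2014).

[CMSS] C. Carminati, S. Marmi, D. Sauzin, A. Sorrentino, *On the regularity of Mather's β-function for standard-like twist maps*, arXiv:2003.01402.

[DF] D. Damanik, J. Fillman, *One-dimensional ergodic Schrödinger operators I. General theory*, Amer. Math. Soc., 2022.

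[E] L. H. Eliasson, *Floquet solutions for the 1-dimensional quasi-periodic Schrödinger equation*, Comm. Math. Phys. 146 (1992).

[EF] P. Etingof, I. Frenkel, *Central extensions of current groups in two dimensions*, Comm. Math. Phys. 165 (1994).

[GJY1] L. Ge, S. Jitomirskaya, J. You, *Kotani theory, Puig's argument, and stability of the Ten Martini Problem*, arXiv:2308.09321.

[GJY2] L. Ge, S. Jitomirskaya, J. You, *The Robust Ten Martini Problem*, arXiv:2609.15812.

[GJY3] L. Ge, S. Jitomirskaya, J. You, *The Supercritical Ten Martini Problem*, arXiv:2611.13068.

[GS] M. Goldstein, W. Schlag, *On resonances and the formation of gaps in the spectrum of quasi-periodic Schrödinger equations*, Ann. of Math. 173 (2011).

[HSY] R. Han, W. Schlag, F. Yang, *Cantor spectrum at a fixed Diophantine frequency*, arXiv:2611.31904.

[Ka] T. Kato, *Perturbation theory for linear operators*, Springer, 1976.

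[Ko] S. Kotani, *Ljapunov indices determine absolutely continuous spectra of stationary random one-dimensional Schrödinger operators*, in *Stochastic analysis (Katata/Kyoto, 1982)*, North-Holland, 1984.

[MS] S. Marmi, D. Sauzin, *A quasianalyticity property for monogenic solutions of small divisor problems*, Bull. Braz. Math. Soc. 42 (2011).

[P] J. Puig, *A nonperturbative Eliasson's reducibility theorem*, Nonlinearity 19 (2006).

[Si] B. Simon, *Kotani theory for one dimensional stochastic Jacobi matrices*, Comm. Math. Phys. 89 (1983).
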